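# Design-Based Bootstrap Inference for Many Subgroups Beyond the Range of the Central Limit Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

Design-based inference for randomized controlled trials (RCTs) usually pairs a normal approximation with a conservative variance estimator. This article studies joint inference on $K$ possibly overlapping subgroup effects among $n$ individuals when the normal approximation is false. Under unequal allocation, normal confidence regions can have coverage tending to zero once $K$ grows faster than $n^{1/2}$, even if the covariance is known. We prove that the ordinary bootstrap remains valid under randomization alone up to $K=o\{(n/\log n)^{2/3}\}$ when individuals have comparable leverage. The result covers every pre-specified convex acceptance region, any allocation ratio, and heterogeneous treatment effects. It rests on a distributional form of Neyman's variance bound: in this range, a convex region with probability above one half under the superpopulation model has, asymptotically, at least that probability under the design. The exponent $2/3$ cannot be improved for these methods. The results extend to clustered RCTs, RCTs with many blocks, and Bernoulli trials.

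## 1. Introduction

Design-based methods treat the study sample and its potential outcomes as fixed, so that all uncertainty comes from random assignment. Their justification has two parts. A finite population central limit theorem (CLT) shows that estimators of average treatment effects (ATEs) are nearly normal [1]. Neyman's bound [2] then shows that the variance formula for independent sampling errs on the safe side. Schochet [3] developed this argument for a fixed number of disjoint baseline subgroups, each containing a fixed share of the sample, and obtained joint normality and tests of equal effects.

Subgroup analyses often go well beyond that setting. Consider the New York City voucher experiment analyzed in [3], which had about 2,000 students and 30 randomization blocks. Its main subgroup finding was sensitive to how race and ethnicity were defined [4]. An analyst who takes this seriously might examine several overlapping definitions, each crossed with grade and baseline achievement. The analyst might then ask whether the effects are all equal, whether any subgroup was harmed, and which unions of subgroups benefited. Each question leads to a different convex acceptance region for a long vector of estimates.

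This article asks whether randomization still justifies standard inference for all such questions when the number of subgroups, $K$, grows with the sample size, $n$. When individuals have comparable leverage, there are three findings.

1. Normal critical values can fail completely once $K/n^{1/2}\to\infty$. No sharper CLT can repair this.
2. Superpopulation and bootstrap critical values are asymptotically conservative for every convex region if $K^{3/2}\log n=o(n)$. They lose nothing when Neyman's bound is attained.
3. Both can fail completely once $K/n^{2/3}\to\infty$.

Thus, Neyman's conclusion holds well past the point where its usual proof stops working. The difficulty is that, between the two thresholds, the true and bootstrap distributions can both be far from normal. With heterogeneous effects, they also differ in covariance and in skewness.

Section 2 reviews earlier work. Section 3 gives the results for completely randomized trials, Section 4 treats other designs, and Section 5 concludes. All proofs are in the Supplementary Materials.

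## 2. Related work

For fixed $K$, Li and Ding [1] give the multivariate finite population CLT. Conservative randomization tests are developed in [5,6], and a design-based bootstrap for a scalar ATE in [7]. Anderson's inequality [8] turns a conservative covariance into conservative coverage for symmetric convex regions. Fogarty [9] recently removed symmetry for Gaussian vectors, provided the region has probability at least one half. Theorem 1(a) below is a non-Gaussian counterpart of that result.

For growing dimension, design-based Berry–Esseen bounds appear in [10,11]. For independent standardized vectors with norm of order $K^{1/2}$, the bounds over convex sets of Bentkus [12] and of Fang and Koike [13] reach dimensions $n^{2/7}$ and, up to logarithms, $n^{2/5}$. The order $n^{1/2}$ is a familiar barrier for normal and bootstrap approximation of an entire vector [14,15]. Far larger dimensions are possible for special regions such as rectangles [16], and Wang [17] applies that theory to overlapping subgroups. Our concern is a guarantee that does not depend on the shape of the region.

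We draw on several earlier ideas. Bootstrap multipliers that preserve skewness go back to Liu [18] and Mammen [19]. Deng and Zhang [20] use third-moment matching to improve on Gaussian approximation for maxima. Zhilova [21] replaces summands by moment-matched vectors that contain a Gaussian component. The comparison of fixed-size and Bernoulli sampling is due to Hájek [22].

## 3. Design-based subgroup analysis for non-clustered RCTs

Consider $n$ individuals, of whom $n^1=np$ are treated and $n^0=nq$ are controls, where $q=1-p$. Let $T_i$ be the treatment indicator. We study a sequence of finite populations and suppress the dependence on $n$. The first two conditions are standard.

*(C1): No interference.* Individual $i$ has fixed potential outcomes $Y_i(1)$ and $Y_i(0)$, and we observe $Y_i(T_i)$.

*(C2): Complete randomization.* All treatment groups of size $n^1$ are equally likely, and $\min(p,q)\ge p_0$ for a constant $p_0>0$.

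### 3.1. ATE estimators and reference distributions

Let $G_{ik}$ indicate membership in subgroup $k\le K$, which has size $n_k$ and share $\pi_k=n_k/n$. Subgroups may overlap. Let $f_i$ be a pre-specified prediction of the outcome, possibly zero. Define vectors $Z_i(t)\in\mathbb R^K$ by

$$Z_{ik}(t)=G_{ik}\{Y_i(t)-f_i\}/\pi_k .$$

Write $\bar Z(t)$ for their population mean and $\bar z^t$ for their observed mean in arm $t$. The vector of subgroup ATEs and its unbiased estimator are

$$\tau=\bar Z(1)-\bar Z(0),\qquad \hat\tau=\bar z^1-\bar z^0. \tag{1}$$

This estimator divides by expected subgroup sizes. It has the form of the linear statistic that underlies the CLT in [3]. Our results hold for arbitrary vectors $Z_i(t)$, so they also cover multiple outcomes.

Put $u_i=\{Z_i(1)-\bar Z(1)\}/n^1$, $w_i=\{Z_i(0)-\bar Z(0)\}/n^0$, and $a_i=pu_i-qw_i$. Define

$$\Sigma=pq\sum_i(u_i+w_i)(u_i+w_i)',\qquad \Delta=\sum_ia_ia_i',\qquad \bar\Sigma=\Sigma+\Delta=\sum_i(p\,u_iu_i'+q\,w_iw_i'). \tag{2}$$

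Apart from a factor $n/(n-1)$, these are the randomization covariance of $\hat\tau$, the unidentified heterogeneity term, and Neyman's upper bound.

We compare $W=\hat\tau-\tau$ with two kinds of reference vector. The *superpopulation* vector, $W^{sp}$, is the error that (1) would have if the two arms were independent samples, drawn with replacement, from $\{Z_i(1)\}$ and $\{Z_i(0)\}$. Its covariance is $\bar\Sigma$.

The *bootstrap* vector, $W^*$, is computed from the data. Let $e_i=\{Z_i(1)-\bar z^1\}/n^1$ for treated individuals and $e_i=-\{Z_i(0)-\bar z^0\}/n^0$ for controls, so that $\hat\Sigma=\sum_ie_ie_i'$ is the Huber–White estimator. Either of the following may be used.

- *Efron's bootstrap* resamples each arm with replacement and sets $W^*=\hat\tau^*-\hat\tau$.
- The *wild bootstrap* sets $W^*=\sum_i\eta_ie_i$, where the $\eta_i$ are independent draws from a fixed bounded distribution with $E\eta=0$ and $E\eta^2=E\eta^3=1$.

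We write $P^*$ for probability given the data. Convex sets are understood to be Borel.

### 3.2. Main result and extensions

Define the largest leverage as

$$h=\max_i\max\{u_i'\Sigma^{-1}u_i,\;w_i'\Sigma^{-1}w_i\}.$$

**Theorem 1.** Assume (C1), (C2), and the following conditions:

*(C3)* $\Sigma$ is nonsingular, and $\bar\Sigma\preceq\kappa\Sigma$ for a constant $\kappa$.

*(C4)* $h\sqrt K\,\log(e+1/h)\to0$.

Then, for either bootstrap, the following hold uniformly over nonrandom convex sets $A\subset\mathbb R^K$:

(a) $P(W^{sp}\in A)\le\max\{P(W\in A),\,1/2\}+o(1)$.

(b) $E\,|P^*(W^*\in A)-P(W^{sp}\in A)|\to0$.

(c) If $\Delta=0$, then $P(W^{sp}\in A)-P(W\in A)\to0$.

**Corollary 1.** Assume (C1)–(C4) and fix $0<\alpha<1/2$. Let $Q$ be any pre-specified real Borel function with convex sublevel sets, which may change with $n$. If $\hat c$ is the $(1-\alpha)$ quantile of $Q(W^*)$ under $P^*$, then

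$$\liminf_{n\to\infty}P\{Q(\hat\tau-\tau)\le\hat c\}\ge1-\alpha .$$

*Remark 1.* For fixed $K$, (C4) reduces to the usual Lindeberg-type condition, $h\to0$. Taking traces in (2) gives $h\ge K/n$. When $h=O(K/n)$, (C4) holds if $K^{3/2}\log n=o(n)$.

*Remark 2.* (C3) allows the heterogeneity term to be of the same order as the variance. It holds with $\kappa=1/p_0$ whenever $c'Z_i(1)$ and $c'Z_i(0)$ have nonnegative population covariance for every $c$.

*Remark 3.* Suppose the subgroups partition the sample, $Y_i(t)-f_i$ is bounded, and the within-subgroup variances of $qY_i(1)+pY_i(0)-f_i$ are bounded away from zero. Then $\Sigma$ and $\bar\Sigma$ lie between constant multiples of $\mathrm{diag}(1/n_k)$, and $h=O(1/n_{\min})$, where $n_{\min}=\min_kn_k$. The theorem therefore applies if $n_{\min}/(\sqrt K\log n_{\min})\to\infty$. Each subgroup needs only slightly more than $\sqrt K$ members.

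*Remark 4.* Corollary 1 addresses each question in Section 1.

- The choice $Q(x)=\min_c\sum_kn_k(x_k-c)^2$ tests equality of effects.
- The choice $Q(x)=\sum_kn_k\min(x_k,0)^2$ tests the null that no subgroup is harmed, since $Q(\hat\tau)\le Q(W)$ under that null.
- A maximum of linear functions gives simultaneous one- or two-sided intervals. These may cover all unions of $K$ disjoint cells, and hence any union selected after seeing the data.

*Remark 5.* The conclusions are unchanged if $W$ and $W^*$ are perturbed by vectors whose $\Sigma^{-1}$-norm is $o_p(K^{-1/4})$ (Lemma A3). This permits pooled adjustment, $f_i=x_i'\hat\beta$, for a fixed number of covariates. Suppose the conditions hold at a nonrandom $\beta$, that $\hat\beta-\beta=O_p(n^{-1/2})$, and that each covariate, treated as an outcome, has a Neyman matrix bounded by a constant multiple of $\Sigma$. The perturbations then have norm $O_p(\sqrt{K/n})$, which is small enough by (C4).

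*Remark 6.* The proof has three stages. First, for the purpose of computing probabilities of convex sets, $W$ can be replaced by a Gaussian vector plus an independent vector that carries all of the skewness but almost none of the variance. That second vector can shift probabilities greatly, but it preserves the concavity behind the Gaussian comparison in [9]. Second, the skewness error caused by effect heterogeneity is offset by an arbitrarily small part of the extra variance, $\Delta$. Third, two independent bootstrap draws match two independent superpopulation draws in three moments, which forces $P^*(W^*\in A)$ to concentrate.

### 3.3. Limits on the number of subgroups

Both thresholds arise in one simple population. Take $K$ disjoint subgroups of size $m$, a multiple of 3, so that $n=Km$. In each subgroup, let $Y_i(1)=Y_i(0)$ equal $2$ for one third of the members and $-1$ for the rest, and set $f_i=0$. Fix a rational $p$ and take $np$ to be an integer. Then (C1)–(C3) hold, $\Delta=0$, and $h$ has exact order $K/n$.

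**Theorem 2.** Consider this population with $m\to\infty$, and fix $0<\alpha<1$.

(a) If $p\ne1/2$ and $K/n^{1/2}\to\infty$, there is a convex $Q$ for which $P\{Q(W)\le\hat c\}\to0$ when $\hat c$ is the $(1-\alpha)$ quantile of $Q$ under $N(0,\Sigma)$ or $N(0,\hat\Sigma)$.

(b) For any $p$, if $K/n^{2/3}\to\infty$, there is a convex $Q$ for which $P\{Q(W)\le\hat c\}\to0$ when $\hat c$ is computed from $W^{sp}$ or from either bootstrap.

For example, if $K\asymp n^{3/5}$ and $p=1/3$, a normal region can have limiting coverage zero, while the bootstrap consistently estimates the probability of each convex region. Part (b) shows that Theorem 1 has the optimal range up to a logarithmic factor.

## 4. Blocked and clustered designs

### 4.1. Blocked RCTs and Bernoulli trials

Suppose that $B$ blocks are randomized independently, using any design within each block. Block $j$ yields an unbiased estimator, $\hat\tau_j$, of a vector $\tau_j\in\mathbb R^K$. For fixed nonnegative weights $\omega_j$ that sum to one, put $\tau=\sum_j\omega_j\tau_j$, $\hat\tau=\sum_j\omega_j\hat\tau_j$, and $X_j=\omega_j(\hat\tau_j-\tau)$. Redefine

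$$\Sigma=\mathrm{Cov}(\hat\tau),\qquad \Delta=\sum_j(EX_j)(EX_j)',\qquad\bar\Sigma=\Sigma+\Delta .$$

Let $h$ be a nonrandom upper bound on $K\sum_j\omega_j^2$ and on every $X_j'\Sigma^{-1}X_j$. The wild bootstrap is now $W^*=\sum_j\eta_j\omega_j(\hat\tau_j-\hat\tau)$. With equal weights, we also allow Efron's bootstrap of whole blocks.

**Theorem 3.** Under (C3) and (C4), Corollary 1 holds for this design. If $\Delta=0$, then $E|P^*(W^*\in A)-P(\hat\tau-\tau\in A)|\to0$ uniformly over convex sets $A$.

This covers matched pairs, trials with many sites, and Bernoulli trials, which have blocks of size one. It also applies to the mean of $n$ independent, identically distributed vectors whose standardized norms are $O(K^{1/2})$. For such means, Efron's bootstrap is consistent on each convex set if $K^{3/2}\log n=o(n)$, whatever the skewness.

### 4.2. Clustered RCTs

Suppose that $M$ clusters are completely randomized, and define

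$$Z_{jk}(t)=\frac{M}{n_k}\sum_{i\in\text{cluster }j}G_{ik}\{Y_i(t)-f_i\}.$$

Then $\bar Z(1)-\bar Z(0)$ is the vector of per-person subgroup ATEs. Because Theorem 1 allows arbitrary vectors, it applies with clusters in place of individuals. Subgroups may be defined at either level.

## 5. Conclusions

Randomization justifies superpopulation and bootstrap inference for every pre-specified convex analysis of up to about $n^{2/3}$ subgroup effects. It does not justify normal critical values beyond $n^{1/2}$. With many subgroups and unequal allocation, resampling individuals within arms therefore has a guarantee that simulating from a normal distribution with a robust covariance matrix lacks.

The results have limits. They are asymptotic, and a logarithmic gap remains at the upper threshold. The region must be fixed in advance, so statistics studentized by a high-dimensional estimated covariance are not covered. Nor do we treat estimators that divide by the realized subgroup sizes. Finally, Theorem 2(b) concerns the reference distributions studied here and does not rule out other methods for larger $K$.

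# Supplementary Materials

## A. Proof of Theorem 1

We first compare sums of independent vectors (A.2–A.5). We then pass to complete randomization (A.6) and to the bootstrap (A.7).

### A.1. Notation and cited results

A linear transformation lets us assume $\Sigma=I$. We work in $\mathbb R^d$, where $d$ is $K$ or $2K$. By (C4), $h\sqrt d\log(1/h)\to0$, so eventually $d\le h^{-2}$, and $h\log(2d)\to0$.

The letters $c$ and $C$ denote positive constants that do not depend on $n$. Every $o(1)$ term is uniform over convex sets and over random vectors that satisfy the stated bounds with given constants. We write $|\cdot|$, $\|\cdot\|$, and $\|\cdot\|_F$ for the Euclidean, operator, and Frobenius norms. The vector $G$ is standard normal. Auxiliary variables are independent of everything else unless stated otherwise.

Write $U\approx V$ if $\sup_A|P(U\in A)-P(V\in A)|=o(1)$, where the supremum is over convex sets. This relation is preserved by mixing and by adding an independent vector.

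A *small sum* is a finite sum of independent, mean-zero vectors $U_i$ with $|U_i|^2\le Ch$ and total covariance at most $CI$. It is *regular* if its covariance is also at least $cI$. The second and third moment tensors of a small sum are the sums of those of its terms.

We use five known facts.

**(F1)** [23,12]. For convex $A$, let $A^\epsilon$ be the set of points within distance $\epsilon$ of $A$, and let $A^{-\epsilon}$ be the set of points whose closed $\epsilon$-ball lies in $A$. Both sets are convex, and $P(G\in A^\epsilon\setminus A^{-\epsilon})\le8d^{1/4}\epsilon$.

**(F2)** [24]. If $A$ is convex and $0<P(sG\in A)<1$, then $y\mapsto\Phi^{-1}\{P(y+sG\in A)\}$ is concave. In particular, $P(y+sG\in A)$ is log-concave in $y$. The first function is also $(1/s)$-Lipschitz, by the Neyman–Pearson lemma.

**(F3)** Geometric Brascamp–Lieb inequality [25]. If orthogonal projections $P_i$ and weights $c_i>0$ satisfy $\sum_ic_iP_i=I$, then $E\prod_ig_i(P_iG)^{c_i}\le\prod_i\{Eg_i(P_iG)\}^{c_i}$ for all $g_i\ge0$.

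**(F4)** Matrix Bernstein inequalities ([26]; [27, Corollary 10.3]). Let $M$ be a sum of positive semidefinite matrices of norm at most $Ch$, with $\|EM\|\le C$. Suppose the terms are independent, or have the form $M_{j,\pi(j)}$ for a fixed array and a uniform permutation $\pi$. Then $P(\|M-EM\|>t)\le2d\exp\{-c\min(t,t^2)/h\}$. Hence $E\|M-EM\|=o(1)$.

**(F5)** [26]. If the $d\times d$ matrix $H$ is a linear function of a centered Gaussian vector, and $\|EHH'\|$ and $\|EH'H\|$ are at most $v$, then $P(\|H\|>t)\le2d\,e^{-t^2/(2v)}$.

### A.2. Sums with random signs

**Lemma A1.** Let $S=\sum_i\varepsilon_ix_i$ be regular, where the $x_i$ are fixed and the $\varepsilon_i$ are independent uniform signs. Then $S\approx N(0,\mathrm{Cov}\,S)$.

*Proof.* After standardizing and multiplying $h$ by a constant, we may assume $\sum_ix_ix_i'=I$ and $0<h_i:=|x_i|^2\le h$. Set $\sigma^2=12h\log(1/h)$ and $r=1/(1+\sigma^2)$, so that $\sigma^2\sqrt d\to0$. Let $G_1$ and $G_2$ be standard normal, and put $U=S+\sigma G_1$.

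*Step 1: $U$ is nearly normal in total variation.* Let $\chi^2$ be the chi-square divergence of the law of $\sqrt r\,U$ from that of $G$. The multivariate Hermite polynomials satisfy $EH_k(\sqrt rU)=r^{|k|/2}EH_k(S)$. Their generating function gives, for $a\in\mathbb C^d$,

$$\sum_k\frac{EH_k(S)}{k!}a^k=Ee^{a\cdot S-a\cdot a/2}=\prod_i\psi(a\cdot x_i),\qquad\psi(z)=e^{-z^2/2}\cosh z .$$

Let the coordinates of $a$ be independent copies of a circular complex normal variable $\zeta$ with $E|\zeta|^2=r$. The monomials $a^k$ are then orthogonal, with $E|a^k|^2=k!\,r^{|k|}$. Parseval's identity and (F3) yield

$$1+\chi^2=\sum_k\frac{r^{|k|}\{EH_k(S)\}^2}{k!}=E\prod_i|\psi(a\cdot x_i)|^2\le\prod_i\left\{E|\psi(\sqrt{h_i}\,\zeta)|^{2/h_i}\right\}^{h_i}. \tag{A.1}$$

Here (F3) is applied in $\mathbb C^d=\mathbb R^{2d}$ to the projections onto $\mathbb Cx_i$, with weights $h_i$.

Fix $0<t\le h$ and write $z=\sqrt t\,\zeta$. On the disc $|z|\le1/2$, the function $\log\psi(z)=-z^4/12+\cdots$ is analytic and bounded in modulus by $|z|^4$. Thus $L=(2/t)\log|\psi(z)|$ satisfies $|L|\le\min(2t|\zeta|^4,|\zeta|^2/2)$ there. Also, $E[L;|z|\le1/2]=0$ by the mean value property. Since $e^L\le1+L+L^2e^{|L|}$,

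$$E[e^L;|z|\le1/2]\le1+4t^2E\big[|\zeta|^8e^{|\zeta|^2/2}\big]\le1+Ch^2 .$$

For all $z$, we have $|\psi(z)|^2\le e^{(\mathrm{Im}\,z)^2}\le e^{|z|^2}$. Because $|\zeta|^2$ is exponential with mean $r$,

$$E[e^L;|z|>1/2]\le r^{-1}\int_{1/(4t)}^\infty e^{-\sigma^2v}\,dv\le Ch^2 .$$

As $\sum_ih_i=d$, (A.1) gives $\chi^2\le e^{Ch^2d}-1=o(1)$. So $U$ is within $o(1)$ of $G+\sigma G_1$ in total variation.

*Step 2: Removing the added noise.* Choose $\epsilon$ with $\sigma/\epsilon\to0$ and $d^{1/4}\epsilon\to0$. We use the fact that multiplying $G$ by $1+O(\sigma^2)$ changes its law by $O(\sigma^2\sqrt d)=o(1)$ in total variation. Let $A$ be convex and nonempty.

If $S\notin A$, there is a unit vector $\nu(S)$ with $\langle y-S,\nu(S)\rangle\le0$ for all $y\in A$. In that case, $U\in A^{-\epsilon}$ requires $\sigma\langle G_1,\nu(S)\rangle\le-\epsilon$. Step 1 and (F1) give

$$P(S\in A)\ge P(U\in A^{-\epsilon})-\sigma^2/\epsilon^2\ge P(G\in A)-o(1).$$

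For the reverse bound, put $V=U+\sigma G_2$, $\tilde V=V/(1+2\sigma^2)$, and $D=2U-V-\tilde V$. Then

$$S-\tilde V=D-\sigma(G_1-G_2).$$

If $S$ were replaced by $G$, a covariance calculation shows that $D$ would be independent of $V$ and normal with covariance at most $4\sigma^2I$. By Step 1, this replacement changes the law of $(U,V)$, and hence that of $(D,V)$, by $o(1)$ in total variation. Also, $G_1-G_2$ is independent of $V$. Therefore, uniformly over unit vectors $\nu(V)$ that depend on $V$,

$$P\{|\langle S-\tilde V,\nu(V)\rangle|>\epsilon\}\le o(1)+C\sigma^2/\epsilon^2=o(1).$$

Let $\nu(V)$ point toward $\tilde V$ from its nearest point in the closure of $A$. If $S\in A$ and $\tilde V\notin A^\epsilon$, then $\langle\tilde V-S,\nu(V)\rangle>\epsilon$. Hence $P(S\in A)\le P(\tilde V\in A^\epsilon)+o(1)\le P(G\in A)+o(1)$. ∎

### A.3. Interpolation in the presence of Gaussian noise

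**Lemma A2.** Let $U=\sum_iU_i$ and $V=\sum_iV_i$ be small sums, and put $D_k=EV^{\otimes k}-EU^{\otimes k}$. Let $F(z)=P(z+sG\in A)$, where $s\ge c$ and $A$ is any Borel set. There are random vectors $S_t$ such that

$$EF(V)-EF(U)=\int_0^1E\left\{\tfrac12\nabla^2F(S_t)[D_2]+\tfrac16\nabla^3F(S_t)[D_3]\right\}dt+O(h\sqrt d). \tag{A.2}$$

*Proof.* Let $\rho(z,y)$ be $F(z+y)$ minus its Taylor polynomial of degree three in $y$. The Gaussian change of measure gives $\rho(z,y)=E[1_A(z+sG)R_{y/s}(G)]$, where $R_y(G)$ is $\exp\{\langle y,G\rangle-|y|^2/2\}$ with its terms of degree at most three in $y$ removed. By orthogonality of the Hermite polynomials, $ER_yR_x=\sum_{k\ge4}\langle y,x\rangle^k/k!$.

Suppose the vectors $y_i$ are independent, with $|y_i|^2\le Ch$ and $\sum_iEy_iy_i'\preceq CI$. Then

$$E\sum_{i,j}\langle y_i,y_j\rangle^2\le\sum_iE|y_i|^4+\Big\|\sum_iEy_iy_i'\Big\|_F^2\le Cd. \tag{A.3}$$

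The Cauchy–Schwarz inequality in $G$ now gives

$$E\sup_z\Big|\sum_i\rho(z,y_i)\Big|\le CE\Big(\sum_{i,j}\langle y_i,y_j\rangle^4\Big)^{1/2}\le Ch\sqrt d. \tag{A.4}$$

Pad the two sums with zeros so that they have equal length. Independently for each $i$, let $\xi_i$ equal $V_i$ with probability $t$ and $U_i$ otherwise. Set $S_t=\sum_i\xi_i$, and let $\mu_i$ be the law of $V_i$ minus the law of $U_i$. Then

$$\frac d{dt}EF(S_t)=\sum_iE\int F(S_t-\xi_i+y)\,d\mu_i(y).$$

If $\tilde\xi_i$ is an independent copy of $\xi_i$, then $S_t-\xi_i+\tilde\xi_i$ has the law of $S_t$. The derivative therefore equals

$$\sum_iE\int F(S_t+y)\,d\mu_i(y)+\sum_iE\int\{F(S_t+y-\xi_i)-F(S_t+y-\xi_i+\tilde\xi_i)\}\,d\mu_i(y).$$

Replace $F$ by its cubic Taylor polynomial at $S_t$. This creates six sums of remainders, each bounded by (A.4). The first sum becomes the integrand in (A.2). The second becomes zero: after averaging over the mean-zero vector $\tilde\xi_i$, its integrand is affine in $y$, and $\mu_i$ annihilates affine functions. ∎

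In particular, if $D_2=D_3=0$, then $sG+U$ and $sG+V$ are within $O(h\sqrt d)$ in total variation. This remains true when $V$ includes an independent centered Gaussian term. For fixed $n$, such a term is a weak limit of sums of arbitrarily small symmetric vectors with the same total covariance, and $F$ is bounded and continuous.

### A.4. Separating skewness from variance

Fix $0<\theta\le1/2$. Let $\chi_i$ equal $1/\theta$ with probability $\theta^3$ and zero otherwise, so that $E\chi_i^2=\theta$ and $E\chi_i^3=1$. For a small sum $U=\sum_iU_i$, define the independent sum

$$U^\theta=N\{0,(1-\theta)\mathrm{Cov}\,U\}+\sum_i\chi_iU_i. \tag{A.5}$$

It has the same first three moments as $U$. Its second term is a small sum, with constants that depend on $\theta$.

**Lemma A3.** Let $U$ be a regular sum.

(a) $U\approx sG+R$ for a constant $s>0$ and a vector $R$ independent of $G$.

(b) $U\approx U^\theta$ for each fixed $\theta$.

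(c) If $V$ is a regular sum with the same second and third moments, then $U\approx V$.

(d) If $S\approx U$ and $|R|=o_p(d^{-1/4})$, where $R$ may depend on $S$, then $E|1_A(S+R)-1_A(S)|\to0$ uniformly over convex $A$.

*Proof.* (a) With independent copies $\tilde U_i$ and signs $\varepsilon_i$, the vector $U$ has the law of

$$\tfrac12\sum_i(U_i+\tilde U_i)+\tfrac12\sum_i\varepsilon_i(U_i-\tilde U_i).$$

Condition on all $U_i$ and $\tilde U_i$. By (F4), the conditional covariance lies between $s^2I$ and $CI$ with probability $1-o(1)$, for a constant $s>0$. On that event, apply Lemma A1 and split $sG$ off the resulting Gaussian vector.

(b) Assign the indices at random to two sets. By (F4), some assignment gives $U=U_{(1)}+U_{(2)}$ with both sums regular. By (a), $U_{(1)}$ supplies Gaussian noise, so Lemma A2 gives $U\approx U_{(1)}+U_{(2)}^\theta$. The Gaussian part of $U_{(2)}^\theta$ now supplies noise, so Lemma A2 also lets us replace $U_{(1)}$ by $U_{(1)}^\theta$.

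(c) The vectors $U^{1/2}$ and $V^{1/2}$ have the same Gaussian part, and their remaining parts have equal second and third moments. Apply Lemma A2 and (b).

(d) Choose $\epsilon=o(d^{-1/4})$ with $P(|R|>\epsilon)\to0$. When $|R|\le\epsilon$, the indicators can differ only if $S\in A^\epsilon\setminus A^{-\epsilon}$. This event has probability $o(1)$ by (a) and (F1). ∎

### A.5. Effect heterogeneity is conservative

**Lemma A4.** Let $X_i$ be independent vectors with $|X_i|^2\le h$, means $a_i$, and covariances $C_i$. Suppose that $\sum_iC_i=I$ and $\Delta:=\sum_ia_ia_i'\preceq\kappa I$. Put $S=\sum_i(X_i-a_i)$. Let $\tilde S$ be any small sum with $E\tilde S^{\otimes k}=\sum_iEX_i^{\otimes k}$ for $k=2,3$. Then, uniformly over convex $A$,

$$P(\tilde S\in A)\le\max\{P(S\in A),1/2\}+o(1).$$

*Proof.* Fix $\theta$ and put $s^2=1-\theta$. By Lemma A3(b),

$$S\approx sG+U,\qquad\tilde S\approx N+sG+V, \tag{A.6}$$

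where $N\sim N(0,s^2\Delta)$ and all terms are independent. The small sums $U$ and $V$ have covariances $\theta I$ and $\theta(I+\Delta)$, and they have the third moments of $S$ and $\tilde S$. We may assume $0<P(G\in A)<1$. Otherwise $A$ is Lebesgue null or conull, and (A.6) already gives the result.

*Step 1: The extra variance in $V$ offsets its different skewness.* We claim that, uniformly over convex $A$,

$$P(sG+V\in A)\le P(sG+U\in A)+4\kappa\theta+o(1). \tag{A.7}$$

Apply Lemma A2. Here $D_2=\theta\Delta$, and $D_3$ is the symmetrization of $\sum_i(3a_i\otimes C_i+a_i^{\otimes3})$. Let $s_1^2=s^2/2\ge1/4$ and $F_1(z)=P(z+s_1G\in A)$, so that $F(z)=EF_1(z+s_1G)$. Put $\Gamma=G/s_1$. One Gaussian integration by parts gives

$$\tfrac12\nabla^2F(z)[D_2]+\tfrac16\nabla^3F(z)[D_3]=E\,\mathrm{tr}\{M\,\nabla^2F_1(z+s_1G)\}, \tag{A.8}$$

where

$$M=\sum_i\Big(\frac\theta2+\frac{\langle a_i,\Gamma\rangle}6\Big)a_ia_i'+\frac{J+J'}4,\qquad J=\sum_ia_i(C_i\Gamma)'.$$

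Differentiating the Gaussian density and applying Cauchy–Schwarz gives $|\nabla F_1|^2\le4F_1$ and $\|\nabla^2F_1\|_F\le6$. Log-concavity gives $\nabla^2F_1\preceq\nabla F_1\nabla F_1'/F_1$. Consequently,

$$\mathrm{tr}(B\,\nabla^2F_1)\le4\|B\|\ \text{ for all }B\succeq0,\qquad|\mathrm{tr}\,\nabla^2F_1|\le6\sqrt d. \tag{A.9}$$

We next show that $M$ is almost positive semidefinite. Put $\tilde a_i=\Delta^{-1/2}a_i$ and $H=\Delta^{-1/2}J$, using the generalized inverse. Then $J=\Delta^{1/2}H$ and $\sum_i\tilde a_i\tilde a_i'\preceq I$. The symmetric matrix with entries $\mathrm{tr}(C_iC_j)$ is entrywise nonnegative with row sums $\mathrm{tr}\,C_i\le h$, so its norm is at most $h$. Hence, for a unit vector $x$,

$$x'E(HH')x\le4\sum_{i,j}\mathrm{tr}(C_iC_j)\langle\tilde a_i,x\rangle\langle\tilde a_j,x\rangle\le4h,$$

$$x'E(H'H)x\le4\sum_{i,j}\langle\tilde a_i,\tilde a_j\rangle\langle C_ix,C_jx\rangle\le4\sum_i|C_ix|^2\le4h.$$

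Let $\lambda=64h\log(1/h)$, and let $\mathcal E$ be the event that $\|H\|^2\le\lambda$ and $\max_i|\langle a_i,\Gamma\rangle|\le\theta$. By (F5), Markov's inequality, and $\sum_i|a_i|^2\le\kappa d$,

$$P(\mathcal E^c)\le2dh^8+C\theta^{-16}\sum_i|a_i|^{16}=O(h^5).$$

On $\mathcal E$, the coefficients of $a_ia_i'$ in $M$ lie in $[\theta/3,2\theta/3]$. Moreover, for unit $x$,

$$\tfrac12|x'Jx|\le\tfrac12\sqrt\lambda\,|\Delta^{1/2}x|\le(\theta/3)\,x'\Delta x+\lambda/\theta .$$

Thus, on $\mathcal E$,

$$0\preceq M+(\lambda/\theta)I\preceq(\kappa\theta+2\lambda/\theta)I.$$

By (A.9), the trace in (A.8) is then at most $4\kappa\theta+14\lambda\sqrt d/\theta=4\kappa\theta+o(1)$.

To handle $\mathcal E^c$, note that $\|M\|_F\le\kappa\sqrt d(1+\sqrt h|\Gamma|)+\sqrt\kappa\|H\|_F$ and $E\|H\|_F^2\le4hd$. So $E\|M\|_F^2\le Cd^2$, and $\mathcal E^c$ contributes $O(dh^{5/2})=o(1)$ to (A.8). These bounds are uniform in $z$, which proves (A.7).

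*Step 2: The remaining Gaussian noise is conservative.* Let $f(y)=\Phi^{-1}\{P(y+sG\in A)\}$. By (F2), $f$ is concave and $\sqrt2$-Lipschitz. Hence $g(y)=Ef(y+U)$ is concave.

Write $U=\sum_iU_i$, and let $v$ be a supergradient of $f$ at $y+U$. Replacing $U_i$ by an independent copy $\tilde U_i$ increases $f(y+U)$ by at most $\langle v,\tilde U_i-U_i\rangle$. The one-sided Efron–Stein inequality and (F4) give

$$\mathrm{Var}\,f(y+U)\le2E\Big\|\sum_i(\tilde U_i-U_i)(\tilde U_i-U_i)'\Big\|=4\theta+o(1).$$

Since $\Phi'<1/2$, it follows that, uniformly in $y$,

$$|P(y+sG+U\in A)-\Phi\{g(y)\}|\le\sqrt\theta+o(1). \tag{A.10}$$

Let $v_0$ be a supergradient of $g$ at zero, and put $\sigma_0^2=\mathrm{Var}\langle v_0,N\rangle$. Then

$$E\Phi\{g(N)\}\le E\Phi\{g(0)+\langle v_0,N\rangle\}=\Phi\Big\{\frac{g(0)}{\sqrt{1+\sigma_0^2}}\Big\}\le\max[\Phi\{g(0)\},1/2]. \tag{A.11}$$

Apply (A.7) to $A-N$, conditionally on $N$. Combining the result with (A.6), (A.10), and (A.11) yields

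$$P(\tilde S\in A)\le\max\{P(S\in A),1/2\}+4\kappa\theta+2\sqrt\theta+o(1).$$

Let $n\to\infty$ and then $\theta\to0$. ∎

### A.6. From Bernoulli trials to complete randomization

**Lemma A5.** Let $(X_i^1,X_i^0)$, $i\le n$, be independent pairs of vectors, independent of the assignment, with $|X_i^t|^2\le Ch$ and $\sum_iEX_i^tX_i^{t\prime}\preceq CI$. Suppose that the vectors $b_i=E(X_i^1-X_i^0)$ sum to zero. Let $S^{CR}$ and $S^{B}$ denote $\sum_iX_i^{T_i}$ under (C2) and under independent Bernoulli($p$) assignment. If $\mathrm{Cov}\,S^B\succeq cI$, then $S^{CR}\approx S^B$.

*Proof.* Taking traces gives $d/n\le Ch$. Let $\ell=\lfloor p_0n/4\rfloor$, and let $S_k$ be the sum under complete randomization with $k$ treated individuals, where $\ell\le k\le n-2\ell$. Generate this design in three steps. Choose $\ell$ disjoint ordered pairs uniformly, treat one member of each pair by a fair coin, and treat $k-\ell$ of the unpaired individuals at random.

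Put $\Omega_i=(\mathrm{Cov}\,X_i^1+\mathrm{Cov}\,X_i^0)/2$. Given the pairs, their contributions are independent, and pair $(i,j)$ has covariance

$$\Omega_i+\Omega_j+(b_i-b_j)(b_i-b_j)'/4.$$

Condition on the set $L$ of first members. For real numbers $x_i$ that sum to zero, expanding the squares gives $\sum_{i\in L,\,j\notin L}(x_i-x_j)^2\ge\ell\sum_ix_i^2$. The expected total covariance of the pairs is therefore at least

$$\frac\ell{n-\ell}\sum_i(\Omega_i+b_ib_i'/4)\succeq\frac\ell{2n}\,\mathrm{Cov}\,S^B,$$

and it is at most $CI$. The second members are the first $\ell$ entries of a uniform permutation of the complement of $L$. So (F4), with zero rows added to the array, shows that the centered contribution of the pairs is conditionally regular with probability $1-o(1)$.

By Lemma A3(a), we may replace the contribution of the pairs by $sG+R$, where the law of $R$ depends only on the pairs. Call the resulting vector $\tilde S_k$. Then $S_k\approx\tilde S_k$ uniformly in $k$.

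To pass from $\tilde S_k$ to $\tilde S_{k+1}$, treat a uniformly chosen member of the set $\mathcal C$ of unpaired controls. Choosing $i$ adds $y_i=X_i^1-X_i^0$. Condition on everything except $G$ and this choice. Since $|\mathcal C|\ge\ell$, the chi-square divergence between the two conditional laws is

$$\frac1{|\mathcal C|^2}\sum_{i,j\in\mathcal C}\big(e^{\langle y_i,y_j\rangle/s^2}-1\big)\le\frac C{n^2}\Big\{\Big|\sum_{i\in\mathcal C}y_i\Big|^2+\sum_{i,j}\langle y_i,y_j\rangle^2\Big\}.$$

The set $\mathcal C$ is a uniform subset of its size, and $\sum_{i\ne j}\langle b_i,b_j\rangle\le0$. So the first term in braces has mean at most $\sum_iE|y_i|^2\le Cd$. The second has mean at most $Cd$ by (A.3). Successive $\tilde S_k$ are thus within $C\sqrt d/n$ in total variation.

Finally, $S^B$ is a mixture of the $S_k$ over a binomial $k$. This $k$ lies in the stated range with probability $1-o(1)$, and $E|k-np|\le\sqrt n$. The total error is $o(1)+C\sqrt{d/n}=o(1)$. ∎

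### A.7. Completing the proofs of Theorem 1 and Corollary 1

Put $X_i=T_iu_i-(1-T_i)w_i$, so that $W=\sum_iX_i$. Let $W^B$ be this sum under Bernoulli($p$) assignment. Under that design, the $X_i$ are independent, their means $a_i$ sum to zero, and their covariances sum to $I$. Lemma A5, with $X_i^1=u_i$ and $X_i^0=-w_i$, gives $W\approx W^B$.

*Parts (a) and (c).* The vector $W^{sp}$ is a regular sum. For $k=2,3$, its moment tensor is

$$\sum_i\{p\,u_i^{\otimes k}+q(-w_i)^{\otimes k}\}=\sum_iEX_i^{\otimes k}.$$

Part (a) follows from Lemma A4. If $\Delta=0$, then every $a_i$ is zero, and part (c) follows from Lemma A3(c).

*Part (b), wild bootstrap.* Let $S=\sum_i\eta_iX_i$ and $\tilde S=\sum_i\tilde\eta_iX_i$ use the same assignment but independent multipliers. By Lemma A5 in $\mathbb R^{2K}$, with $b_i=0$, we may compute convex probabilities for $(S,\tilde S)$ under Bernoulli assignment.

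Under that design, $(S,\tilde S)$ is a regular sum. Every mixed moment of order at most three vanishes, because one of the two multipliers appears to the first power. Its second and third moments are therefore those of two independent copies of $W^{sp}$. Applying Lemma A3(c) to $A\times\mathbb R^K$ and $A\times A$ gives, under (C2),

$$EP^*(S\in A)=P(W^{sp}\in A)+o(1),\qquad E\{P^*(S\in A)\}^2=P(W^{sp}\in A)^2+o(1).$$

This proves (b) with $S$ in place of $W^*$. If $\bar\eta^t$ is the mean multiplier in arm $t$, then

$$W^*-S=-\bar\eta^1\sum_iT_iu_i+\bar\eta^0\sum_i(1-T_i)w_i.$$

This difference has mean squared norm $O(K/n)=O(h)=o(K^{-1/2})$. Lemma A3(d) completes the argument.

*Part (b), Efron's bootstrap.* We have $|e_i|^2\le4h$. By (F4), $\|\sum_iX_iX_i'-\bar\Sigma\|=o_p(1)$. Centering within arms subtracts a positive semidefinite matrix with expected trace $O(K/n)$, so $\|\hat\Sigma-\bar\Sigma\|=o_p(1)$. With probability $1-o(1)$, both bootstrap vectors are therefore regular sums given the data. Both have moment tensors $\sum_ie_i^{\otimes k}$ for $k=2,3$. By Lemma A3(c), their conditional probabilities of convex sets differ by $o(1)$. ∎

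*Proof of Corollary 1.* Fix $\beta$ with $1/2<\beta<1-\alpha$, and let $c_\beta$ be the $\beta$ quantile of $Q(W^{sp})$. The set $\{Q<c_\beta\}$ is convex and has superpopulation probability at most $\beta$. By Theorem 1(b), its bootstrap probability is below $1-\alpha$ with probability tending to one. On that event, $\hat c\ge c_\beta$.

The convex set $\{Q\le c_\beta\}$ has superpopulation probability at least $\beta>1/2$. Theorem 1(a) then gives $P\{Q(W)\le c_\beta\}\ge\beta-o(1)$. Let $\beta$ increase to $1-\alpha$. ∎

## B. Proof of Theorem 2

Here $\Sigma=2I/(mpq)$, and we again standardize. Let $x_i$ be $Y_i(0)/\sqrt{2m}$ times the coordinate vector for the subgroup of individual $i$. Then $\sum_ix_ix_i'=I$ and $W=\sum_i\xi_ix_i$, where $\xi_i=(T_i-p)/\sqrt{pq}$. Define

$$Q_1(z)=\sum_k\{z_k^2-\mathrm{sign}(q-p)\sin z_k\},\qquad Q_2(z)=\sum_k(z_k^2-\cos z_k).$$

Both functions have Hessian between $I$ and $3I$, and both satisfy $|\nabla Q(z)|\le2|z|+\sqrt K$.

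### B.1. Reduction to independent weights

Suppose that $|S|^2=O_p(K)$. Let $v_1,\dots,v_M$ be a list with $M\asymp n$ for which $|\sum_iv_i|^2$ and $\|\sum_iv_iv_i'\|_F^2$ are $O_p(K)$. Given $S$, the list, and a number $L=O_p(\sqrt n)$, let $D$ be the sum of $L$ uniform draws from the list, with or without replacement.

The conditional mean of $D$ has norm $O_p(\sqrt{K/n})$. Its conditional covariance is at most $(L/M)\sum_iv_iv_i'$, which has norm $O_p(1)$ and trace $O_p(K/\sqrt n)$. Taylor's theorem and $K\le n$ give

$$Q(S+D)-Q(S)=O_p(\sqrt K). \tag{B.1}$$

We use (B.1) to make three reductions. The required bounds on $S$ and on the lists follow by taking expectations.

1. In Efron's bootstrap and in $W^{sp}$, replace the number of draws in each arm by a Poisson variable with the same mean. The larger sample is the smaller one plus $O_p(\sqrt n)$ fresh draws, so (B.1) applies. Efron's bootstrap becomes a wild bootstrap with $\eta\sim\text{Poisson}(1)-1$. Note also that $N(0,\hat\Sigma)$ is the wild bootstrap with normal multipliers.
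2. Drop the within-arm centering from each bootstrap. As in A.7, this moves the vector by $O_p(\sqrt{K/n})$, and so changes $Q$ by $O_p(\sqrt K)$.
3. Replace complete randomization by Bernoulli assignment. This can be done by switching $O_p(\sqrt n)$ randomly chosen members of one arm, so (B.1) applies again.

Up to an error of $O_p(\sqrt K)$ in $Q$, each vector in the theorem thus has the form $S=\sum_i\zeta_ix_i$. The weights $\zeta_i$ are independent draws from a fixed distribution with mean zero, variance one, and finite moments of all orders.

Put $\mu_3=(q-p)/\sqrt{pq}$ and $\mu_4=(1-3pq)/(pq)$. The relevant moments are as follows.

| Vector | $E\zeta^3$ | $E\zeta^4$ |
|---|---|---|
| $W$ | $\mu_3$ | $\mu_4$ |
| $N(0,\Sigma)$ | $0$ | $3$ |
| $N(0,\hat\Sigma)$ | $0$ | $3\mu_4$ |
| $W^{sp}$ | $\mu_3$ | $\mu_4+3$ |
| Either bootstrap | $\mu_3$ | $\mu_4E\eta^4\ge2\mu_4$ |

The last entry uses $E\eta^4\ge1+(E\eta^3)^2$.

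### B.2. Comparing the distributions

The coordinates $S_k$ are independent and have bounded fourth moments. Hence $Q(S)=EQ(S)+O_p(\sqrt K)$. Each coordinate has variance one, third cumulant $k_3=E\zeta^3/\sqrt{2m}$, and fourth cumulant $k_4=3(E\zeta^4-3)/(2m)$. Expanding the characteristic function at 1 gives

$$E\sin S_k=-e^{-1/2}\frac{k_3}6+O(m^{-3/2}),\qquad E\cos S_k=e^{-1/2}\Big(1+\frac{k_4}{24}-\frac{k_3^2}{72}\Big)+O(m^{-3/2}).$$

If $p\ne1/2$, the center of $Q_1(W)$ exceeds that under either normal reference by order $K/\sqrt m$. This dominates $\sqrt K$ when $K/m=K^2/n\to\infty$.

For any $p$, the center of $Q_2(W)$ exceeds that under $W^{sp}$ or either bootstrap by order $K/m$. This dominates $\sqrt K$ when $K/m^2=K^3/n^2\to\infty$.

In each case, let $c_n$ be the midpoint of the two centers. Then $P\{Q(W)>c_n\}\to1$, while the reference statistic exceeds $c_n$ with unconditional probability tending to zero. Markov's inequality gives $P(\hat c\le c_n)\to1$, so coverage tends to zero. ∎

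## C. Proof of Theorem 3

Standardize so that $\Sigma=I$. The $X_j$ are independent, their means sum to zero, and $W=\sum_jX_j$. Let the unconditional law of $S=\sum_j\eta_jX_j$ take the place of $W^{sp}$. Lemmas A4 and A3(c) give the analogues of Theorem 1(a) and (c).

The argument with two sets of multipliers in A.7 applies directly, without Lemma A5. It shows that $E|P^*(S\in A)-P(S\in A)|=o(1)$. The difference $W^*-S=-(\sum_j\eta_j\omega_j)W$ has mean squared norm $K\sum_j\omega_j^2\le h$. Lemma A3(d) therefore gives the analogue of Theorem 1(b) for the wild bootstrap.

With equal weights, put $e_j=X_j-W/B$. Then $|e_j|^2\le4h$. Also, $\sum_je_je_j'=\sum_jX_jX_j'-WW'/B$ is within $o_p(1)$ of $\bar\Sigma$ in operator norm, by (F4) and $K/B\le h$. Efron's bootstrap and the wild bootstrap have equal conditional second and third moments, so Lemma A3(c) extends the conclusion to Efron's bootstrap. The proof of Corollary 1 now applies without change. ∎
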